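\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Gw}{\Omega}
\newcommand{\bdw}{\partial\Omega}
\newcommand{\KF}{\mathbb K_F}
\newcommand{\Mp}{\mathcal M^+}
\newcommand{\Mm}{\mathcal M^-}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Proof}{\noindent\textit{Proof.}\hskip 2mm}
\newcommand{\Proofof}[1]{\medskip\noindent\textit{Proof of #1.}\hskip 2mm}
\newcommand{\Remark}{\noindent\textit{Remark.}\hskip 2mm}
\newcommand{\Step}[1]{\smallskip\noindent\textit{#1}\hskip 2mm}
\newcommand{\Head}[2]{\medskip\noindent\textbf{#1}\hskip 2mm\emph{#2}\par\medskip}
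\newcommand{\Fact}[1]{\medskip\noindent\textbf{#1}- }
\newcommand{\qed}{\hfill$\square$\medskip}

\title{\bf Boundary trace of positive solutions of Bellman equations
in Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
{\bf\small Abstract}

\vspace{3mm}
\parbox{4.5in}{\small We extend the Herglotz--Martin representation to
the fully nonlinear equation $F(x,D^2u)=0$ in a bounded Lipschitz
domain, where $F$ is a supremum of uniformly elliptic linear operators,
for instance Pucci's maximal operator. We define a boundary trace in the
class of finite measures. Every positive solution has a trace, and every
non-zero positive measure is the trace of exactly one positive solution,
which depends on it continuously. The proof rests on a minimum principle
that also yields a relative Fatou theorem. A generic solution has only
one trace; for Pucci's operator in the plane, only affine functions can
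have more. We then solve $-F(x,D^2u)+g(u)=0$ with measure boundary data
in the subcritical range.}
\end{center}

\tableofcontents

\section{Introduction}

Let $\Gw$ be a bounded Lipschitz domain in $\mathbb R^N$, $N\geq2$. This
article describes, in terms of measures on $\bdw$, all the positive
solutions of
\begin{equation}\label{eq}
 F(x,D^2u)=0\quad\text{in }\Gw,
\end{equation}
and applies the description to the equation with absorption
\begin{equation}\label{eqg}
 -F(x,D^2u)+g(u)=0\quad\text{in }\Gw.
\end{equation}
Here $F$ is a \emph{Bellman operator},
\[
 F(x,M)=\sup_{i\in I}\tr\big(A_i(x)M\big).
\]
The matrices $A_i(x)$ are symmetric, with eigenvalues in a fixed interval
$[\lambda,\Lambda]\subset(0,\infty)$. For some $\sigma\in(0,1)$, the
family $\{A_i\}$ is bounded in $C^\sigma$ on each compact subset of
$\Gw$. No regularity up to the boundary is required. The model is Pucci's
maximal operator $\Mp$, for which $\{A_i\}$ consists of all the constant
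matrices with eigenvalues in $[\lambda,\Lambda]$.

For the Laplacian, the positive solutions of \eqref{eq} are the integrals
of the Martin kernel against positive measures on $\bdw$ (Hunt and
Wheeden \cite{HW}). Bauman \cite{Ba} proved the same for linear operators
in non-divergence form. The trace theory of $-\Delta u+g(u)=0$ is built
on this representation. For powers in smooth domains it has led, through
the work of Le Gall, Dynkin, Kuznetsov, Mselati, Marcus and V\'eron, to a
complete classification of the positive solutions; see \cite{Dy,Ma}.
Marcus and V\'eron \cite{MV} took the theory to Lipschitz domains, where
the trace is defined by means of harmonic measure. Ancona and Marcus
\cite{AM} developed it further.

When the principal part is nonlinear, the first step of this program is
missing: solutions cannot be superposed, and there is no kernel to
integrate. Armstrong, Sirakov and Smart \cite{ASS} classified positive
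solutions in cones with a single singular point. Fatou theorems for
nonlinear equations were obtained by linearization in \cite{FGMS}. We
know of no earlier description of the whole set of positive solutions of
\eqref{eq}, even for $\Mp$ in a disc.

The results are arranged below under five headings. In A--D, a
\emph{solution} means a solution of \eqref{eq}.

\Head{A.}{The boundary trace of a positive solution.}

Fix $x_0\in\Gw$ and smooth domains $\Gw_n\Subset\Gw_{n+1}$ with
$x_0\in\Gw_1$ and $\bigcup\Gw_n=\Gw$. Let $H_n[f]$ be the solution in
$\Gw_n$ which equals $f$ on $\partial\Gw_n$. Put
$\delta(x)=\dist(x,\bdw)$. We write $f=o(1+u)$ if $f/(1+u)\to0$ uniformly
as $\delta\to0$. Non-negative continuous functions form the cone $C_+$,
and finite positive measures on $\bdw$ form the cone
$\mathfrak M_+(\bdw)$.

Although solutions cannot be added, their boundary data can be multiplied
by continuous functions.

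\begin{proposition}\label{p:rel}
Let $u$ be a positive solution and $\phi\in C_+(\bar\Gw)$. Then
$H_n[\phi u]$ converges locally uniformly to a function $H^u[\phi]$. It
is the only solution $v$ such that
\begin{equation}\label{relbc}
 v=\phi u+o(1+u).
\end{equation}
In particular it depends only on $u$ and on the restriction of $\phi$ to
$\bdw$.
\end{proposition}

\begin{definition}\label{d:trace}
A measure $\mu\in\mathfrak M_+(\bdw)$ is a \emph{boundary trace} of the
positive solution $u$ if
\begin{equation}\label{trace}
 \mu(\bdw)=u(x_0),\qquad
 \int_{\bdw}\phi\,d\mu\leq H^u[\phi](x_0)\quad\forall\phi\in C_+(\bdw).
\end{equation}
\end{definition}

If $F$ is linear, applying \eqref{trace} to $\phi$ and to
$\max\phi-\phi$ gives
\begin{equation}\label{dyn}
 \int_{\bdw}\phi\,d\mu=\lim_{n\to\infty}
 \int_{\partial\Gw_n}\phi u\,d\omega_n,
\end{equation}
where $\omega_n$ is the harmonic measure of $\Gw_n$ at $x_0$. For the
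Laplacian this is the trace used in \cite[Definition 3.6]{MV}, that is,
the Martin measure of $u$.

\Head{B.}{Measure data: the representation theorem.}

The main result is the following.

\begin{theorem}\label{t:main}
{\rm(i)} Every positive solution has a boundary trace. Its traces form a
convex, weakly compact set.

\noindent{\rm(ii)} Every non-zero $\mu\in\mathfrak M_+(\bdw)$ is a
boundary trace of exactly one positive solution, denoted by $\KF[\mu]$.

\noindent{\rm(iii)} The map $\KF$ is positively homogeneous. If
$\mu_j\rightharpoonup\mu\neq0$ weakly, then $\KF[\mu_j]\to\KF[\mu]$ in
$C^2_{\rm loc}(\Gw)$.

\noindent{\rm(iv)} Let $O\subset\bdw$ be relatively open. Then $\KF[\mu]$
tends to zero at every point of $O$ if and only if $\mu(O)=0$.
\end{theorem}

Thus $\KF$ is a nonlinear Poisson integral whose range is the set of all
positive solutions. It can be computed as follows. Let $\mu$ have mass
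one and let $\{\chi_i\}$ be a partition of unity on $\bdw$. Among the
solutions with continuous boundary values $\sum t_i\chi_i$, $t_i\geq0$,
and with value $1$ at $x_0$, choose one that maximizes
$\sum(\int\chi_i\,d\mu)\log t_i$. These solutions converge to $\KF[\mu]$
as the mesh of the partition tends to zero.

The convexity of $F$ is essential. The analogue of (ii) is false for the
minimum of two operators with constant coefficients; see the end of
Section 4.

\Head{C.}{Non-tangential limits and comparison of solutions.}

For $y\in\bdw$ put $\Gamma_\beta(y)=\{x\in\Gw:|x-y|<\beta\delta(x)\}$. We
always take $\beta$ so large that $y$ lies in the closure of
$\Gamma_\beta(y)$ for every $y$. Having fixed $\beta$, we write
\[
 f^*(y)=\limsup_{x\to y,\;x\in\Gamma_\beta(y)}f(x).
\]

\begin{theorem}\label{t:fatou}
Let $\mu$ be a trace of the positive solution $u$, and let $v$ be any
positive solution.

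\noindent{\rm(i)} The quotient $v/u$ has a finite non-tangential limit
$\mu$-a.e., and
\begin{equation}\label{num}
 \int_{\bdw}(v/u)^*\,d\mu\leq v(x_0).
\end{equation}

\noindent{\rm(ii)} If $(v/u)^*\geq1$ $\mu$-a.e., then $v\geq u$ in $\Gw$.

\noindent Conversely, let $u$ be a positive solution and
$\mu\in\mathfrak M_+(\bdw)$, with $\mu(\bdw)=u(x_0)$. If \eqref{num}
holds for every positive solution $v$, then $\mu$ is a trace of $u$.
\end{theorem}

An inequality of the form \eqref{num} defines the num\'eraire portfolio
in mathematical finance \cite{KK} and the num\'eraire e-variable in
statistics \cite{LRR}. We borrow two devices from that subject: the
maximization of a logarithmic mean, and the derivation of uniqueness from
$t+t^{-1}\geq2$. The difficulty here is that $\mu$ may be singular with
respect to the harmonic measure of every linear operator below $F$. Then
$u$ has no finite boundary values on the set that carries $\mu$, and
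\eqref{num} has to be extracted from the behaviour of $v/u$ inside $\Gw$.
We do this by means of a minimum principle (Theorem \ref{t:min}). For
harmonic functions, principles of this kind go back to Beurling, Maz'ya
and Dahlberg \cite{Da}, and the use of balls approaching the boundary
non-tangentially goes back to \cite{HW}.

\Head{D.}{Solutions with a single trace.}

Unlike the Poisson integral, $\KF$ need not be one-to-one. If $F=\Mp$ and
$\lambda<\Lambda$, the harmonic measure of each of the operators
$\tr(A_iD^2)$ is a trace of $u\equiv1$. This phenomenon is exceptional.

\begin{theorem}\label{t:single}
{\rm(i)} Let $u$ be a positive solution such that $F(x,\cdot)$ is
differentiable at $D^2u(x)$ for every $x\in\Gw$. Then $u$ has only one
trace. It is given by \eqref{dyn}, where $\omega_n$ is the harmonic
measure of the operator obtained by linearizing $F$ at $u$.

\noindent{\rm(ii)} Let $N=2$, and assume that $F(x,\cdot)$ is
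differentiable at every $M\neq0$ with $F(x,M)=0$. Then every positive
solution which is not affine has only one trace. This applies to $\Mp$.

\noindent{\rm(iii)} For every $F$ and $N$, the solutions with only one
trace form a dense $G_\delta$ in the compact space of positive solutions
with $u(x_0)=1$.
\end{theorem}

\Head{E.}{The equation with absorption: the subcritical case.}

Let $\alpha^*$ be the infimum of the numbers $\alpha>0$ for which there
is a constant $C$ such that $h\leq Ch(x_0)\delta^{-\alpha}$ for every
positive solution $h$ of \eqref{eq}. It is finite, by Harnack's
inequality. Put $q^*=1+2/\alpha^*$. For the Laplacian in a $C^2$ domain,
$q^*=(N+1)/(N-1)$.

\begin{theorem}\label{t:abs}
Let $g$ be locally Lipschitz and nondecreasing on $[0,\infty)$, with
$g(0)=0$ and $g(t)\leq C(1+t^q)$ for some $q\in(1,q^*)$. For every
non-zero $\mu\in\mathfrak M_+(\bdw)$, equation \eqref{eqg} has exactly
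one positive solution $u_\mu$ such that
\begin{equation}\label{absbc}
 u_\mu=\KF[\mu]+o\big(1+\KF[\mu]\big).
\end{equation}
It depends continuously on $\mu$. Every positive solution of \eqref{eqg}
dominated by a solution of \eqref{eq} is of the form $u_\mu$.

If $g(t)=t^q$ with $q>q^*$, there is a measure $\mu$ for which no
positive solution of \eqref{eqg} satisfies \eqref{absbc}.
\end{theorem}

This extends to Bellman operators the subcritical existence and
uniqueness theorem of \cite{MV} for finite positive measures. We do not
treat unbounded Borel data for \eqref{eqg}, and we do not determine which
measures are attained when $q\geq q^*$.

\section{Boundary value problems}

\subsection{Classical estimates in Lipschitz domains}

We collect the known results that will be used. Unless otherwise
indicated, constants depend only on $N,\lambda,\Lambda,\Gw$ and $x_0$.
Until Section 6, solutions and supersolutions refer to \eqref{eq}. We put
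$\Mm(M)=-\Mp(-M)$.

\Fact{A.1} Solutions are of class $C^2$ and satisfy interior
$C^{2,\sigma'}$ estimates for some $\sigma'>0$. The Dirichlet problem in
$\Gw_n$ with continuous data has a unique solution \cite{Sa,CC}. The same
holds for \eqref{eqg} with non-negative data, when $g$ is locally
Lipschitz and nondecreasing with $g(0)=0$. The difference $z$ of two
solutions satisfies
\begin{equation}\label{pucci}
 \Mm(D^2z)\leq0\leq\Mp(D^2z),
\end{equation}
so the strong maximum principle applies to it.

A \emph{supersolution} is a continuous function with $F(x,D^2w)\leq0$ in
the viscosity sense. Since $F(x,\cdot)$ is sublinear, sums and positive
multiples of $C^2$ supersolutions are supersolutions. So is the minimum
of two supersolutions, and so is the function obtained from a
supersolution $w$ by replacing it by $H_n[w]$ in $\Gw_n$.

\Fact{A.2} There are $r_0,c_0>0$ such that, for $y\in\bdw$ and
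$r\leq r_0$, we have $|B_r(y)\setminus\Gw|\geq c_0r^N$ and there is a
point $P_r(y)\in\Gw\cap B_r(y)$ with $\delta(P_r(y))\geq c_0r$. Given
$b>1$, two points with $\delta(x),\delta(x')\geq r/b$ and
$|x-x'|\leq br$ can be joined by a Harnack chain of at most $n(b)$ balls
of radius $c(b)r$. The doubles of these balls stay at distance at least
$c(b)r$ from $\bdw$. Finally, $\delta^{-s}\in L^1(\Gw)$ for $s<1$.

\Fact{A.3} By the Krylov--Safonov estimates \cite[Chapter 4]{CC} and A.2,
there is $\alpha>0$ such that every positive solution $u$ satisfies
\begin{equation}\label{growth}
 u\leq Cu(x_0)\,\delta^{-\alpha}
\end{equation}
and
\begin{equation}\label{unif}
 \lim_{\kappa\to0}\ \sup_{x\in\Gw}\
 \osc_{B_{\kappa\delta(x)}(x)}\log u=0.
\end{equation}
By A.1, the positive solutions with $u(x_0)=1$ form a compact subset of
$C^2_{\rm loc}(\Gw)$. Among positive continuous functions, property
\eqref{unif} is preserved by taking minima and by modifications on a
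compact set.

\Fact{A.4} Call a linear operator $L=\tr(a(x)D^2)$ \emph{subordinate} if
$a=\sum\zeta_lA_{i_l}$, where $\{\zeta_l\}$ is a smooth, locally finite
partition of unity in $\Gw$. Every supersolution is then
$L$-superharmonic. The Dirichlet problem for $L$ with continuous data is
solvable in each open subset of $\Gw$ that has an exterior cone at every
boundary point \cite{Mi}.

For every solution $h$ and every $\eps>0$, there is a subordinate
operator with $Lh\geq-\eps$ in $\Gw$. Indeed, each point has a
neighborhood in which $\tr(A_iD^2h)>-\eps$ for some $i$.

\Fact{A.5} The \emph{boundary Harnack principle} \cite{Ba,FGMS,DS} holds
with constants $C_0,M_0$ that are the same for all subordinate operators
$L$. Let $\xi\in\bdw$ and $M_0r\leq r_0$. If $h_1,h_2\geq0$ are
$L$-harmonic in $\Gw\cap B_{M_0r}(\xi)$ and vanish continuously on
$\bdw\cap B_{M_0r}(\xi)$, then
\[
 h_1(x)\,h_2(P_r(\xi))\leq C_0\,h_2(x)\,h_1(P_r(\xi))
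 \quad\forall x\in\Gw\cap B_r(\xi).
\]

\Fact{A.6} For small $\gamma_0>0$ there is $\rho\in C^2(\Gw)$ such that
\begin{equation}\label{barrier}
 \Mp(D^2\rho)=-\delta^{\gamma_0-2},\qquad
 c\,\delta^{\gamma_0}\leq\rho\leq C\delta^{\gamma_0}.
\end{equation}
It is the limit of the solutions with truncated right-hand side and zero
boundary values. The upper bound is the weighted estimate of \cite{CS}.
The lower bound follows by comparison with a paraboloid in
$B_{\delta(x)/2}(x)$. This is a strong barrier in the sense of Ancona
\cite{An}.

\subsection{Boundary data relative to a positive solution}

\begin{lemma}\label{l:loc}
There are $\gamma>0$ and, for each $r\in(0,r_0]$, a constant $C_r$ with
the following property. Let $y\in\bdw$ and let
$z\in C^2(\Gw_n)\cap C(\bar\Gw_n)$ satisfy
\[
 \Mp(D^2z)\geq0,\quad z\leq\delta^{-\alpha}\ \text{ in }\Gw_n,\qquad
 z\leq0\ \text{ on }\partial\Gw_n\cap B_r(y).
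\]
Then $z(x)\leq C_r|x-y|^\gamma$ in $\Gw_n\cap B_{r/2}(y)$.
\end{lemma}

\Proof Extended by zero, $z_+$ is a viscosity subsolution for $\Mp$ in
$B_r(y)$. Choose $p>0$ with $p\alpha<1$. The local maximum principle
\cite[Theorem 4.8(2)]{CC} with exponent $p$, together with A.2, bounds
$z_+$ in $B_{r/2}(y)$ by a constant depending on $r$.

For $s\leq r/2$ put $m(s)=\sup_{B_s(y)}z_+$. The function $m(s)-z_+$ is a
non-negative supersolution for $\Mm$ in $B_s(y)$. It equals $m(s)$ on
$B_{s/2}(y)\setminus\Gw$. By A.2 and the weak Harnack inequality,
$m(s/2)\leq(1-c)m(s)$. Iteration gives the result. \qed

\Proofof{Proposition \ref{p:rel}} Put $v_n=H_n[\phi u]$. Then
$(\min\phi)u\leq v_n\leq(\max\phi)u$. Let $m$ and $m'$ be the infimum and
the supremum of $\phi$ in $\bar\Gw\cap B_r(y)$. The functions $v_n-m'u$
and $mu-v_n$ satisfy \eqref{pucci}, are at most $(\osc\phi)u$, and are
non-positive on $\partial\Gw_n\cap B_r(y)$.

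Let $v$ be the limit of a subsequence of $\{v_n\}$. By \eqref{growth} and
Lemma \ref{l:loc}, after changing $C_r$,
\begin{equation}\label{est}
 |v(x)-\phi(y)u(x)|\leq\Big(\osc_{\bar\Gw\cap B_r(y)}\phi\Big)u(x)
 +C_r(\osc\phi)\,u(x_0)\,|x-y|^\gamma
\end{equation}
for $y\in\bdw$ and $x\in\Gw\cap B_{r/2}(y)$. Taking for $y$ a boundary
point nearest to $x$, we obtain \eqref{relbc}.

Let $v'$ be another solution satisfying \eqref{relbc}, and let $\eps>0$.
The supersolution $v'+\eps(1+u)$ dominates $v$ near $\bdw$, hence in
$\Gw$. Therefore $v\leq v'$, and by symmetry $v=v'$. It follows that the
whole sequence converges. \qed

Note that $H^1[\phi]$ is the solution of the ordinary Dirichlet problem
in $\Gw$ with boundary values $\phi$.

\begin{lemma}\label{l:prop}
{\rm(i)} The map $\phi\mapsto H^u[\phi]$ is nondecreasing, subadditive
and positively homogeneous, and $H^u[1]=u$.

\noindent{\rm(ii)} If $v=H^u[\phi]$ is positive, then
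$H^v[\psi]=H^u[\psi\phi]$.

\noindent{\rm(iii)} If positive solutions $u_j$ converge locally
uniformly to $u>0$, then $H^{u_j}[\phi]\to H^u[\phi]$ locally uniformly.
\end{lemma}

\Proof Statement (i) follows from the same properties of $H_n$. In (ii)
we have $v\leq(\max\phi)u$, so that
$H^v[\psi]=\psi v+o(1+v)=\psi\phi u+o(1+u)$. In (iii), every limit point
of $H^{u_j}[\phi]$ is a solution satisfying \eqref{est}, hence
\eqref{relbc}. In both cases we conclude by uniqueness. \qed

\section{A minimum principle}

For $\kappa\in(0,1/4]$ let $Q(x)$ be the closed ball with center $x$ and
radius $\kappa\delta(x)$. Let $T$ be a finite union of disjoint balls of
this form, and let $h\geq0$ be $L$-harmonic in $\Gw$. We denote by $R^Th$
the function in $C(\bar\Gw)$ which equals $h$ on $T$, vanishes on $\bdw$
and is $L$-harmonic in $\Gw\setminus T$. Clearly $0\leq R^Th\leq h$.

The following linear lemma is proved in the Appendix. What matters is
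that its constants do not depend on $L$.

\begin{lemma}\label{l:shield}
Given $\beta$ and $\kappa$, there are $M\geq4$, $c_1\in(0,1)$ and
$\eta_0>0$ with the following property. Let $y\in\bdw$ and
$x_1,\dots,x_k\in\Gamma_\beta(y)$. Put $r_j=|x_j-y|$, and assume that
$r_1\leq\eta_0$ and $r_{j+1}\leq r_j/M$ for $j<k$. Put $r_{k+1}=r_k/M$
and $T=\bigcup_jQ(x_j)$.

If $L$ is subordinate, and $h\geq0$ is $L$-harmonic in $\Gw$ and vanishes
continuously on $\bdw\setminus B_{r_{k+1}}(y)$, then
\[
 R^Th(x_0)\geq\big(1-(1-c_1)^k\big)h(x_0).
\]
\end{lemma}

\begin{theorem}\label{t:min}
Let $u$ be a positive solution and $w$ a positive supersolution with
property \eqref{unif}. Let $E_1,\dots,E_m$ be disjoint compact subsets of
$\bdw$, and suppose that $(w/u)^*\geq t_i>0$ on $E_i$. Then, at every
point of $\Gw$,
\begin{equation}\label{min}
 \inf\big\{H^u[\phi]:\ \phi\in C_+(\bdw),\
 \phi\geq t_i\text{ on }E_i\ \ \forall i\big\}\leq w.
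\end{equation}
\end{theorem}

\Proof The statement does not involve the reference point, so it suffices
to prove it at $x_0$. By homogeneity we may replace the $t_i$ by
$\theta t_i$, with $\theta<1$ arbitrary. Since $u$ and $w$ satisfy
\eqref{unif}, we may then assume that, for some $\kappa\in(0,1/4]$, each
$y\in E_i$ is a limit of points $x\in\Gamma_\beta(y)$ such that
\begin{equation}\label{good}
 w\geq t_iu\quad\text{on }Q(x).
\end{equation}

\Step{Step 1: Choice of $\phi$.} Fix $\eps\in(0,1)$, and choose $k$ with
$(1-c_1)^k<\eps$. Let $d\in(0,r_0]$ be such that the sets $E_i$ are at
distance at least $2d$ from each other. Let $0<\eta<\min(\eta_0,d/4)$.

For $y\in E_i$ choose $k$ points in $\Gamma_\beta(y)\cap B_\eta(y)$ which
satisfy \eqref{good} and are spaced as in Lemma \ref{l:shield}. Denote by
$T(y)$ and $r(y)$ the corresponding set $T$ and radius $r_{k+1}$. Then
$T(y)\subset B_{2\eta}(y)$ and $r(y)<\eta$.

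Cover $E_i$ by finitely many balls $B_{r(y_l)}(y_l)$, $l\in I_i$, with
$y_l\in E_i$; the index sets $I_i$ are taken to be disjoint. Choose
$\chi_l\in C_+(\bar\Gw)$, supported in these balls, such that
$\phi_i=\sum_{l\in I_i}\chi_l$ is at most $1$ in $\bar\Gw$ and equals $1$
on $E_i$. Put
\[
 \phi=\sum_it_i\phi_i,\qquad h=H^u[\phi].
\]
The function $\phi$ competes in \eqref{min}.

\Step{Step 2: Linearization and decomposition of $h$.} By A.4 there is a
subordinate operator $L$ with $Lh\geq-\eps$. Let $h_{l,n}$ be the
$L$-harmonic function in $\Gw_n$ with boundary values $\chi_lu$. As $u$
is $L$-superharmonic, $\sum_{l\in I_i}h_{l,n}\leq u$. Along a
subsequence, each $h_{l,n}$ converges to an $L$-harmonic function
$h_l\geq0$, and
\begin{equation}\label{sumh}
 \sum_{l\in I_i}h_l\leq u.
\end{equation}
By \eqref{growth} and Lemma \ref{l:loc}, $h_l$ vanishes continuously on
$\bdw\setminus\supp\chi_l$. If $y\in E_i$ and $i'\neq i$, then
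$\phi_{i'}=0$ in $B_d(y)$. Hence the same lemma gives
\begin{equation}\label{cross}
 \sum_{l\in I_{i'}}h_l\leq C'\eta^\gamma\quad\text{in }\Gw\cap B_{2\eta}(y).
\end{equation}
Here $C'$ depends on $d$ and $u(x_0)$, but not on $\eps$, $\eta$ or $L$.

Put $\zeta(x)=\big((\operatorname{diam}\Gw)^2-|x-x_0|^2\big)/(2N\lambda)$.
Then $\zeta\geq0$ and $L\zeta\leq-1$, so $h-\eps\zeta$ is
$L$-subharmonic. By \eqref{relbc}, $h\leq\phi u+\eps_n(1+u)$ on
$\partial\Gw_n$, with $\eps_n\to0$. Therefore
\[
 h-\eps\zeta\leq\sum_i\sum_{l\in I_i}t_ih_{l,n}+\eps_n(1+u)
 \quad\text{in }\Gw_n,
\]
and in the limit
\begin{equation}\label{hle}
 h(x_0)\leq\eps\zeta(x_0)+\sum_i\sum_{l\in I_i}t_ih_l(x_0).
\end{equation}

\Step{Step 3: Comparison with $w$.} Put
\[
 p=\sum_i\sum_{l\in I_i}t_i\,R^{T(y_l)}h_l .
\]
This function vanishes on $\bdw$ and is $L$-harmonic outside the compact
set $\bigcup_lT(y_l)$. On $T(y_l)$, $l\in I_i$, relations \eqref{sumh},
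\eqref{cross} and \eqref{good} give
\[
 p\leq t_iu+C''\eta^\gamma\leq w+C''\eta^\gamma,\qquad
 C''=C'\sum_{i'}t_{i'}.
\]
Since $w$ is positive and $L$-superharmonic, $p\leq w+C''\eta^\gamma$
throughout $\Gw$. On the other hand, by Lemma \ref{l:shield},
$R^{T(y_l)}h_l(x_0)\geq(1-\eps)h_l(x_0)$ for every $l$. With \eqref{hle}
this yields
\[
 H^u[\phi](x_0)\leq\eps\zeta(x_0)+\frac{w(x_0)+C''\eta^\gamma}{1-\eps}.
\]
As $\eps$ and $\eta$ are arbitrarily small, \eqref{min} follows. \qed

\begin{corollary}\label{c:num}
If $\mu$ is a trace of $u$ and $w$ is a positive supersolution with
property \eqref{unif}, then
\[
 \int_{\bdw}(w/u)^*\,d\mu\leq w(x_0).
\]
\end{corollary}

\Proof The supremum of $w/u$ over $\Gamma_\beta(y)\cap B_r(y)$ is lower
semicontinuous in $y$, so $(w/u)^*$ is a Borel function. By inner
regularity, its integral is the supremum of the sums $\sum t_i\mu(E_i)$,
with $E_i$ and $t_i$ as in Theorem \ref{t:min}. By \eqref{trace}, such a
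sum is at most $H^u[\phi](x_0)$ for every $\phi$ competing in
\eqref{min}. \qed

For a compact set $E\subset\bdw$ put
\[
 u_E=\inf\{H^u[\phi]:\ \phi\in C_+(\bdw),\ \phi\geq1\text{ on }E\}.
\]
If $\mu$ is a trace of $u$, then $\mu(E)\leq u_E(x_0)$. The case $m=1$ of
Theorem \ref{t:min} reads
\begin{equation}\label{min1}
 (w/u)^*\geq t\ \text{ on }E\quad\Longrightarrow\quad
 w\geq t\,u_E\ \text{ in }\Gw.
\end{equation}

\begin{lemma}\label{l:uE}
The function $u_E$ is a solution with $0\leq u_E\leq u$. If it is not
identically zero, then $(u_E)_E=u_E$.
\end{lemma}

\Proof Let $\phi_j=(1-j\dist(\cdot,E))_+$. If $\phi\geq1$ on $E$ and
$\eps>0$, then $\phi_j\leq\phi+\eps$ on $\bdw$ for large $j$. Hence $u_E$
is the decreasing limit of the solutions $H^u[\phi_j]$, and so it is a
solution. By \eqref{est} it vanishes continuously on $\bdw\setminus E$.
Consequently $(1-\phi_j)u_E=o(1+u_E)$ for each $j$. If $u_E>0$, this
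means that $H^{u_E}[\phi_j]=u_E$, and we let $j\to\infty$. \qed

\Proofof{Theorem \ref{t:fatou}} (i) Inequality \eqref{num} is contained
in Corollary \ref{c:num}, and it shows that $(v/u)^*<\infty$ $\mu$-a.e.
Let $0<a<b$, and let $E$ be a compact set on which $(v/u)^*>b$ and
$(u/v)^*>1/a$. We claim that $u_E=0$.

If not, let $s\in[1,\infty)$ be the largest number such that
$u\geq su_E$. Then $(v/u_E)^*\geq sb$ on $E$. By \eqref{min1}, applied
with $u_E$ in place of $u$, and by Lemma \ref{l:uE}, we get
$v\geq sb\,u_E$. Hence $(u/u_E)^*\geq sb/a$ on $E$. The same argument now
gives $u\geq(sb/a)u_E$, which contradicts the choice of $s$.

Thus $\mu(E)=0$. Letting $a,b$ run through the positive rationals and
$\beta$ through the large integers, we find that $v/u$ has a
non-tangential limit $\mu$-a.e.

(ii) Let $w_n$ be the supersolution obtained from $\min(u,v)$ by
replacing it by $H_n[\min(u,v)]$ in $\Gw_n$. It has property
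\eqref{unif}, and $(w_n/u)^*=1$ $\mu$-a.e. By Corollary \ref{c:num},
\[
 w_n(x_0)\geq\mu(\bdw)=u(x_0).
\]
But $w_n\leq u$, and both functions are solutions in $\Gw_n$. By the
strong maximum principle, $u=w_n\leq v$ in $\Gw_n$. This holds for every
$n$.

We turn to the converse. Taking $v=1$ in \eqref{num}, we see that
$(1/u)^*<\infty$ $\mu$-a.e. Let $\phi\in C_+(\bdw)$, $\eps>0$ and
$v=H^u[\phi+\eps]$. By \eqref{relbc}, $(v/u)^*=\phi+\eps$ wherever
$(1/u)^*$ is finite. Hence
$\int\phi\,d\mu\leq v(x_0)\leq H^u[\phi](x_0)+\eps u(x_0)$, which gives
\eqref{trace}. \qed

\section{Measure data}

By Lemma \ref{l:prop}(iii), the relation between solutions and traces is
closed. That is, if $\mu_j$ is a trace of $u_j$, $u_j\to u>0$ locally
uniformly and $\mu_j\rightharpoonup\mu$, then $\mu$ is a trace of $u$.

\Proofof{Theorem \ref{t:main}}

\Step{Step 1: Existence of a trace.} The functional
$\phi\mapsto H^u[\phi_+](x_0)$ is sublinear on $C(\bdw)$. By the
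Hahn--Banach theorem it dominates a linear functional which takes the
value $u(x_0)$ at $\phi=1$. This functional is non-positive on
non-positive functions, so it is a positive measure, and it satisfies
\eqref{trace}. Conditions \eqref{trace} clearly define a convex, weakly
compact set. This proves (i).

\Step{Step 2: Existence of a solution with given trace.} If $\mu$ is a
trace of $u$ and $t>0$, then $t\mu$ is a trace of $tu$. So we may assume
that $\mu(\bdw)=1$.

Take a finite continuous partition of unity on $\bdw$ whose supports have
diameter at most $1/j$. Let $\chi_1,\dots,\chi_m$ be those of its members
for which $c_i=\int\chi_i\,d\mu$ is positive; thus $\sum c_i=1$. For
$t\in[0,\infty)^m$ put
\[
 \Phi(t)=H^1\Big[\sum_it_i\chi_i\Big](x_0).
\]
This function is continuous, convex and positively homogeneous. Moreover
$\Phi(t)\geq t_iH^1[\chi_i](x_0)$, and $H^1[\chi_i](x_0)>0$ by the strong
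maximum principle. Hence $\{\Phi\leq1\}$ is compact and convex.

Let $\tau$ maximize $\sum c_i\log t_i$ on this set. Then $\tau_i>0$ for
all $i$, and $\Phi(\tau)=1$. Differentiating along the segment from
$\tau$ to a point $t$ of the set, we get $\sum c_it_i/\tau_i\leq1$. By
homogeneity,
\begin{equation}\label{euler}
 \sum_ic_i\,t_i/\tau_i\leq\Phi(t)\quad\forall t\in[0,\infty)^m.
\end{equation}

Put $u_j=H^1[\sum\tau_i\chi_i]$, so that $u_j(x_0)=1$. Let
$\psi\in C_+(\bdw)$, and let $\psi_i$ be its minimum on $\supp\chi_i$. By
Lemma \ref{l:prop}(i),(ii) and \eqref{euler},
\[
 H^{u_j}[\psi](x_0)=H^1\Big[\psi\sum_i\tau_i\chi_i\Big](x_0)
 \geq\Phi(\psi_1\tau_1,\dots,\psi_m\tau_m)\geq\sum_ic_i\psi_i .
\]
The last sum tends to $\int\psi\,d\mu$ as $j\to\infty$. By A.3, a
subsequence of $\{u_j\}$ converges to a positive solution $u$ with
$u(x_0)=1$. By Lemma \ref{l:prop}(iii), $\mu$ is a trace of $u$.

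\Step{Step 3: Uniqueness.} Let $\mu$ be a trace of both $u$ and $v$.
Apply Theorem \ref{t:fatou}(i) to $v/u$ and to $u/v$. We find that $v/u$
has a non-tangential limit $\ell\in(0,\infty)$ $\mu$-a.e., and that
\[
 \int_{\bdw}\big(\ell+\ell^{-1}\big)\,d\mu\leq v(x_0)+u(x_0)=2\mu(\bdw).
\]
Therefore $\ell=1$ $\mu$-a.e. By Theorem \ref{t:fatou}(ii), $v\geq u$ and
$u\geq v$. This proves (ii). It also shows that the whole sequence
$\{u_j\}$ of Step 2 converges.

\Step{Step 4: Continuity and support.} Homogeneity was noted in Step 2.
Let $\mu_j\rightharpoonup\mu\neq0$. Then $\KF[\mu_j](x_0)\to\mu(\bdw)$,
so by A.3 the sequence $\KF[\mu_j]$ is relatively compact. Every limit
point has the trace $\mu$, and (iii) follows from Step 3.

Let $u=\KF[\mu]$. Suppose that $u$ vanishes continuously on $O$, and let
$\phi\in C_+(\bdw)$ be supported in $O$. Then $\phi u=o(1+u)$, so
$H^u[\phi]=0$. Hence $\mu(O)=0$.

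Conversely, let $\mu(O)=0$ and $y\in O$. Choose $\phi\in C(\bar\Gw)$ with
$0\leq\phi\leq1$, $\phi=0$ near $y$ and $\phi=1$ on $\bdw\setminus O$.
Then $H^u[\phi]\leq u$, and by \eqref{trace} equality holds at $x_0$.
Thus $u=H^u[\phi]$, and $u$ tends to zero at $y$ by \eqref{est}. This
proves (iv). \qed

\Remark For an infimum of linear operators, $H^u$ is superadditive, and
the natural definition of trace is \eqref{trace} with the inequality
reversed. The trace then fails to determine the solution.

Let $\Gw$ be the unit disc, $x_0=0$, and consider the minimum of $\Delta$
and $L_s=\Delta+s(\partial_1^2-\partial_2^2)$. Write the harmonic measure
of $L_s$ at $0$ as $\varpi_s=f_s\varpi_0$. The density $f_s(\vartheta)$
is smooth in $(s,\vartheta)$. For a harmonic polynomial $h$,
\[
 \int h\,d\varpi_s=h(0)+\tfrac s4\,(\partial_1^2h-\partial_2^2h)(0)+O(s^2).
\]
Hence $f_s=1+2s\cos2\vartheta+O(s^2)$, and the harmonic extension $u_s$
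of $f_s$ satisfies $L_su_s=8s^2+O(s^3)$. So, for small $s\neq0$, both $1$
and $u_s$ are positive solutions. Every solution is a subsolution for
$L_s$ and for $\Delta$. The first fact shows that $\varpi_s$ is a trace
of $1$, and the second that $f_s\varpi_0=\varpi_s$ is a trace of $u_s$.

\section{Solutions with a single trace}

Let $\mu$ be a trace of $u$ and let $\phi\in C(\bar\Gw)$, $|\phi|\leq1$.
For $|t|<1$ put $u_t=H^u[1+t\phi]$. By \eqref{trace},
\[
 u(x_0)+t\int_{\bdw}\phi\,d\mu\leq u_t(x_0),
\]
with equality at $t=0$. Therefore
\begin{equation}\label{deriv}
 \int_{\bdw}\phi\,d\mu=\frac{d}{dt}u_t(x_0)\Big|_{t=0}
 \quad\text{whenever the derivative exists.}
\end{equation}

\Proofof{Theorem \ref{t:single}} We treat (i) and (ii) together. In case
(ii), $u$ satisfies \eqref{pucci} in the plane, so
$\partial_1u-i\partial_2u$ is a quasiregular map. It is not constant,
hence $D^2u\neq0$ a.e. \cite{AIM}. In both cases the matrix
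$a(x)=D_MF(x,D^2u(x))$ is thus defined a.e., and in case (i) it is
continuous. Put $L=\tr(aD^2)$. By homogeneity, $Lu=0$.

Let $\psi_t=(u_t-u)/t$. Then $|\psi_t|\leq u$, so $u_t\to u$ in
$C^2_{\rm loc}$. Applying \eqref{est} to $1+t\phi$ and dividing by $|t|$,
we get
\begin{equation}\label{psit}
 \psi_t=\phi u+o(1+u)\quad\text{uniformly in }t.
\end{equation}
If $A$ is a subgradient of $F(x,\cdot)$ at $D^2u_t(x)$, then at the point
$x$
\[
 \tr\big(aD^2(u_t-u)\big)\leq0\leq\tr\big(AD^2(u_t-u)\big).
\]
Consequently $\tr(a_tD^2\psi_t)=0$ a.e., where $a_t(x)$ is a convex
combination of $a(x)$ and such a subgradient. By the upper semicontinuity
of the subdifferential, $a_t\to a$ as $t\to0$. The convergence is locally
uniform in case (i). In case (ii) it holds boundedly a.e.

It follows that $\{\psi_t\}$ is bounded in $W^{2,N}_{\rm loc}$ for small
$t$. In case (i) this is the interior $L^p$ estimate for small
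perturbations of continuous coefficients \cite[Section 9.5]{GT}. In case
(ii) it is the interior $W^{2,2}$ estimate, which holds in the plane for
all measurable, uniformly elliptic coefficients \cite{AIM}.

Every limit point $\psi$ of $\psi_t$ as $t\to0$ therefore lies in
$W^{2,N}_{\rm loc}$ and satisfies $L\psi=0$. By \eqref{psit},
$\psi=\phi u+o(1+u)$. Since $L(1+u)=0$, Aleksandrov's maximum principle
\cite[Theorem 9.1]{GT} shows that there is only one such function. Hence
$\psi_t\to\psi$, and \eqref{deriv} gives $\int\phi\,d\mu=\psi(x_0)$ for
every trace $\mu$. In case (i),
\[
 \psi(x_0)=\int_{\partial\Gw_n}\psi\,d\omega_n
 =\int_{\partial\Gw_n}\phi u\,d\omega_n+o(1),
\]
which is \eqref{dyn}.

Finally, if $N=2$, $M\neq0$ and $\Mp(M)=0$, then $M$ has one positive and
one negative eigenvalue. So $\Mp$ is differentiable at $M$.

(iii) For $\phi\in C(\bdw)$, let $D_\phi(u)$ be the oscillation of
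$\int\phi\,d\mu$ as $\mu$ runs through the traces of $u$. Since the trace
relation is closed, $D_\phi$ is upper semicontinuous. The solutions with
one trace are the common zeros of $D_\phi$ for $\phi$ in a countable
dense set. Hence they form a $G_\delta$.

Given $u$, the function $\phi\mapsto H^u[\phi](x_0)$ is convex and
continuous on the open cone of strictly positive functions in $C(\bdw)$.
By Mazur's theorem \cite[Theorem 1.20]{Ph}, it is G\^ateaux
differentiable at some points $\phi_j$ converging uniformly to $1$. Put
$v_j=H^u[\phi_j]$. Since $H^{v_j}[1+t\phi]=H^u[\phi_j+t\phi\phi_j]$,
relation \eqref{deriv} shows that $v_j$ has only one trace. Moreover
$v_j/v_j(x_0)\to u$. \qed

\section{Equation with absorption}

\begin{lemma}\label{l:Z}
Let $g$ be as in the first part of Theorem \ref{t:abs}. There is
$\gamma_1>0$ such that, for every positive solution $h$ of \eqref{eq},
there exists $Z\in C^2(\Gw)$ with
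\[
 F(x,D^2Z)\leq-g(h),\qquad 0\leq Z\leq C\delta^{\gamma_1}(1+h).
\]
The constant depends on $h$ only through an upper bound for $h(x_0)$.
\end{lemma}

\Proof Choose $\alpha>\alpha^*$ with $\alpha(q-1)<2$. Then choose
$\theta\in(0,1)$ so small that $\alpha(q-1+\theta)+\gamma_0\theta\leq2$.
With $\rho$ as in A.6, put
\[
 z=(1+h)^{1-\theta}\rho^\theta .
\]
The function $(s,t)\mapsto s^{1-\theta}t^\theta$ is concave and
increasing in each variable. Hence, for every $i\in I$,
\[
 \tr(A_iD^2z)\leq(1-\theta)\frac{z}{1+h}\tr(A_iD^2h)
 +\theta\frac z\rho\tr(A_iD^2\rho)\leq-c\,z\,\delta^{-2},
\]
by \eqref{barrier}. On the other hand, since $1+h\leq C\delta^{-\alpha}$,
\[
 g(h)\leq C(1+h)^q=Cz\,(1+h)^{q-1+\theta}\rho^{-\theta}
 \leq Cz\,\delta^{-2}.
\]
A large multiple of $z$ has the required properties, with
$\gamma_1=\gamma_0\theta$. \qed

\Proofof{Theorem \ref{t:abs}}

\Step{Step 1: Existence.} Let $h=\KF[\mu]$ and let $Z$ be as in Lemma
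\ref{l:Z}. Let $u_n$ solve \eqref{eqg} in $\Gw_n$ with $u_n=h$ on
$\partial\Gw_n$. Then $0\leq u_n\leq h$, and the sequence decreases to a
solution $u$ of \eqref{eqg}. Since
\[
 F(x,D^2(u_n+Z))\leq g(u_n)-g(h)\leq0,
\]
we have $u_n+Z\geq h$. Therefore
\begin{equation}\label{sandwich}
 h-C\delta^{\gamma_1}(1+h)\leq u\leq h,
\end{equation}
which implies \eqref{absbc}. If $u$ were identically zero, $h$ would tend
to zero at $\bdw$, which is impossible. So $u>0$, by the strong maximum
principle.

\Step{Step 2: Uniqueness and continuity.} Let $u'$ be another positive
solution satisfying \eqref{absbc}, and let $\eps>0$. Since $g$ is
nondecreasing, $u'+\eps(1+h)$ is a supersolution of \eqref{eqg}. It
dominates $u$ near $\bdw$, hence in $\Gw$. Thus $u\leq u'$, and by
symmetry $u=u'$.

Let $\mu_j\rightharpoonup\mu\neq0$. By Theorem \ref{t:main}(iii), every
limit point of $\{u_{\mu_j}\}$ satisfies \eqref{sandwich}, so it equals
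$u_\mu$.

\Step{Step 3: Dominated solutions.} Let $u$ be a positive solution of
\eqref{eqg} dominated by a solution of \eqref{eq}. As
$F(x,D^2u)\geq0$, the functions $H_n[u]$ increase to a positive solution
$h\geq u$ of \eqref{eq}. Let $Z$ correspond to $h$. Then $u+Z$ is a
supersolution of \eqref{eq}, so $H_n[u]\leq u+Z$, and \eqref{sandwich}
holds. By Theorem \ref{t:main}, $h=\KF[\mu]$ for some $\mu$. Hence
$u=u_\mu$.

\Step{Step 4: The case $q>q^*$.} Put $b=2/(q-1)$, so that $b<\alpha^*$.
By the definition of $\alpha^*$, there are positive solutions $h_j$ of
\eqref{eq} and points $x_j\in\Gw$ with $h_j(x_0)=1$ and
$h_j(x_j)\geq4^j\delta(x_j)^{-b}$. The function $w=\sum2^{-j}h_j$ is a
supersolution of \eqref{eq}. The functions $H_n[w]$ decrease to a
solution $h$ which dominates every $2^{-j}h_j$. Thus $\delta^bh$ is
unbounded. Let $\mu$ be a trace of $h$.

Every positive solution $u$ of \eqref{eqg} satisfies $\Mp(D^2u)\geq u^q$.
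Comparison with $CR^b(R^2-|x-x'|^2)^{-b}$ in balls $B_R(x')\subset\Gw$
gives the Keller--Osserman bound $u\leq C\delta^{-b}$. Condition
\eqref{absbc} would imply $h\leq2u+1$ near $\bdw$, a contradiction. \qed

\section{Appendix--Iteration of the boundary Harnack inequality}

Here we prove Lemma \ref{l:shield}. The constants below may depend on
$\beta$ and $\kappa$, but not on $L$, $y$ or $k$. We take $\eta_0$ small
in comparison with $r_0$ and $\delta(x_0)$, and write $Q_j=Q(x_j)$. Since
$\kappa\leq1/4$,
\[
 Q_j\subset\{\tfrac34r_j\leq|x-y|\leq\tfrac54r_j\},\qquad
 \dist(Q_j,\bdw)\geq\frac{3r_j}{4\beta}.
\]
In particular the balls $Q_j$ are disjoint. We may assume that $h>0$.

Fix $j\leq k$ and put $r=r_j$. Let $f$ be the $L$-harmonic function in
\[
 D=\Gw\setminus\big(\bar B_{2r_{j+1}}(y)\cup Q_j\big)
\]
which equals $h$ on $\partial Q_j$ and $0$ on the rest of $\partial D$.
Then $0\leq f\leq h$. Extended by $h$ to $Q_j$, the function $f$ is
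$L$-superharmonic in $\Gw\setminus\bar B_{2r_{j+1}}(y)$.

\Step{Step 1.} We claim that, if $M$ is large enough, there is
$c_1\in(0,1)$ such that
\begin{equation}\label{fh}
 f\geq c_1h\quad\text{in }\Gw\setminus B_{2r}(y).
\end{equation}
Put $\tau=1/(4\beta M_0)$, where we may assume that $M_0\geq1$. Consider
first a point $x\in\Gw$ with $|x-y|\leq3r$ and $\delta(x)\geq c_0\tau r$.
By A.2 it can be joined to $x_j$ by a Harnack chain of bounded length
whose doubled balls stay at distance at least $cr$ from $\bdw$. We fix
$M\geq4$ with $M>2/c$, so that these balls avoid $\bar B_{2r_{j+1}}(y)$.
By Harnack's inequality, $h$ is comparable to $h(x_j)$ on $Q_j$ and at
$x$. The weak Harnack inequality for $f$, applied along the chain, then
gives
\begin{equation}\label{deep}
 f(x)\geq c_2h(x).
\end{equation}

Next let $x\in\Gw\cap\partial B_{2r}(y)$ with $\delta(x)<\tau r$, and let
$\xi$ be a nearest boundary point. The ball $B_{M_0\tau r}(\xi)$ meets
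neither $Q_j$ nor $\bar B_{2r_{j+1}}(y)$. In this ball $f$ and $h$ are
$L$-harmonic and vanish continuously on $\bdw$. Inequality \eqref{deep}
holds at $P_{\tau r}(\xi)$, so A.5 gives $f(x)\geq(c_2/C_0)h(x)$.

Thus \eqref{fh} holds on $\Gw\cap\partial B_{2r}(y)$. Outside $B_{2r}(y)$
both functions are $L$-harmonic and vanish on $\bdw$, and the claim
follows from the maximum principle.

\Step{Step 2.} The function $z=h-R^Th$ satisfies $0\leq z\leq h$,
vanishes on $T$ and is $L$-harmonic in $\Gw\setminus T$. Hence it is
$L$-subharmonic in $\Gw$. Put
\[
 m_j=\sup\{z(x)/h(x):\ x\in\Gw\setminus B_{2r_j}(y)\},\qquad
 j=1,\dots,k+1.
\]
Then $m_{k+1}\leq1$. For $j\leq k$, with $D$ and $f$ as above, we have
$z\leq m_{j+1}(h-f)$ on $\partial D$. Indeed, on $\partial Q_j$ and on
$\bdw\cap\partial D$ both sides vanish, and on
$\Gw\cap\partial B_{2r_{j+1}}(y)$ this is the definition of $m_{j+1}$.

The inequality therefore holds in $D$, and \eqref{fh} gives
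$m_j\leq(1-c_1)m_{j+1}$. Since $x_0\notin B_{2r_1}(y)$, we conclude that
\[
 h(x_0)-R^Th(x_0)\leq m_1h(x_0)\leq(1-c_1)^kh(x_0).
\]
\qed

\end{document}
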